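\documentclass[leqno]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Critical affine recursions with arbitrary matrices]{On the invariant
measure of the recursion $X_n=A_nX_{n-1}+B_n$ with arbitrary invertible
matrices in the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the recursion $X_n=A_nX_{n-1}+B_n$ on $\R^d$, where the $A_n$ are
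invertible random matrices with top Lyapunov exponent zero. No irreducibility,
proximality or positivity of the matrices is assumed, and no density. Suppose
that the coefficients have small moments, that some product of the matrices is
a contraction, and that no proper affine subspace is invariant. We prove that
there is exactly one invariant Radon measure $\nu$, up to a constant, whether
the chain is recurrent or transient, and that
$\nu(|x|\le z)\sim C(\log z)^p$. The number $p\ge1$ is the persistence exponent
of a Brownian last passage problem determined by the matrices. In general it is
not an integer.
\end{abstract}
\maketitle

\section{Introduction and the main result}

Let $g_n=(B_n,A_n)$ be independent random elements of
$\R^d\times GL_d(\R)$ with common law $\mu$. The subject of this paper is the
Markov chain
\begin{equation}\label{chain}
X_0^x=x,\qquad X_n^x=A_nX_{n-1}^x+B_n .
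\end{equation}
We regard $g=(b,a)$ both as the affine map $x\mapsto ax+b$ and as the linear
map $(x,s)\mapsto(ax+sb,s)$ of $\R^{d+1}$. Put $R_n=g_1\cdots g_n$ and
$\Lambda_n=A_1\cdots A_n$, so that $X_n^x$ has the law of $R_nx$. Let $\Gamma$
be the semigroup generated by the support of $\mu$. An element of $\Gamma$ is
called a \emph{contraction} if its linear part has spectral radius less than
one. A measure $\nu$ on $\R^d$ is \emph{invariant} if $\mu*\nu=\nu$, where
$$
\mu*\nu(f)=\iint f(gx)\,\nu(dx)\,\mu(dg).
$$

The behavior of the chain depends on the top Lyapunov exponent
$\lambda=\lim\frac1n\E\log\|\Lambda_n\|$. When $\lambda<0$ there is a unique
invariant probability \cite{BP}, and its power tail is described by the theorem
of Kesten and its extensions \cite{K,GL}.

\medskip

In the critical case $\lambda=0$ one has to work with infinite measures. For
scalar multipliers $A_n>0$, Babillot, Bougerol and \'Elie \cite{BBE} showed
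that there is a unique invariant Radon measure $\nu$. Buraczewski \cite{Bu} and
Brofferio, Buraczewski and Damek \cite{BBD} found its behavior at infinity. It
is asymptotically homogeneous, and in particular
$\nu(|x|\le z)\sim C\log z$. Kolesko \cite{Ko} treated similarities.

For matrices, existence and uniqueness of $\nu$ are stated as an open question
in \cite{BPP}. That paper settles it for positive matrices with comparable
entries, and Grama, Mentemeier and Xiao \cite{GMX} recently bounded the mass of
annuli in that setting. For strongly irreducible and proximal matrices, Aoun,
Brofferio and Peign\'e proved recurrence \cite{ABP1} and then uniqueness
\cite{ABP2}.

In all these situations $\log\|\Lambda_n\|$ behaves like a single centered
random walk. The chain is then recurrent, and uniqueness is deduced from
recurrence and local contraction. This picture is wrong in general. Three
independent copies of the scalar chain already form a transient chain, and for
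triangular matrices $\log\|\Lambda_n\|$ is not asymptotically Gaussian.

\medskip

We remove all assumptions on the algebraic structure of the matrices. We say
that $\mu$ satisfies hypothesis {\bf (H)} if
\begin{itemize}
\item $\E\big[\|A_1\|^\delta+\|A_1^{-1}\|^\delta+|B_1|^\delta\big]<\infty$ for
some $\delta>0$;
\item $\lambda=0$, and $\Gamma$ contains a contraction;
\item no proper affine subspace of $\R^d$ is invariant under $\Gamma$.
\end{itemize}
For $d=1$ and $A_1>0$, the last two conditions are exactly the criticality and
nondegeneracy conditions of \cite{BBE}. The contraction cannot be dispensed
with: a random walk on $\mathbb Z\subset\R$ has many invariant Radon measures.

\medskip

The growth of $\nu$ is given by an exponent which we now define. Assume that
the Zariski closure of the linear parts of $\Gamma$ is connected. The general
case is reduced to this one in Section \ref{s-red}.

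Let $\cA$ be the algebra of operators on $\R^{d+1}$ spanned by $\Gamma$ and the
identity, and let $V=\R^d\times\{0\}$. Write $\cA=\mathfrak s\oplus\mathfrak r$,
where $\mathfrak r$ is the radical and $\mathfrak s$ is a semisimple subalgebra
(Wedderburn's theorem). Let $V_j$ be the simple $\cA$-modules and $e_j$ the
units of the corresponding simple components of $\mathfrak s$. Thus $e_j$ acts
as the identity on $V_j$ and as zero on the other simple modules. Denote by
$\|\cdot\|_j$ the operator norm on $V_j$ and by $\lambda_j\le0$ the top
Lyapunov exponent there.

Call $j$ \emph{critical} if $\lambda_j=0$. Let $I$ be the set of critical $j$
for which $V_j$ is a composition factor of $V$. It is not empty. A \emph{chain}
is a sequence $\bi=(i_1,\dots,i_m)$ in $I$, with $i_h\ne i_{h+1}$, such that
$$
e_{i_1}\cA\, e_{i_2}\cA\cdots\cA\, e_{i_m}V\ne\{0\}.
$$
Since $e_i\cA e_j\subset\mathfrak r$ for $i\neq j$, chains have length at most
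$d$. Let $\cC$ be the set of chains.

The covariance matrix of $(\log\|R_n\|_j)_{j\text{ critical}}$, divided by $n$,
has a limit $\Phi$ (Lemma \ref{l-irr}). Let $\beta$ be a Brownian motion with
covariance $\Phi$. Let $\tau$ be the first time $t$ at which
$$
\max_{\bi\in\cC}\ \max_{0=t_0\le\dots\le t_m=t}\
\sum_{h=1}^m\big(\beta_{i_h}(t_h)-\beta_{i_h}(t_{h-1})\big)
$$
reaches the level $1$, and put
\begin{equation}\label{def-p}
p=\sup\big\{s:\ \E\,\tau^{s/2}<\infty\big\}.
\end{equation}

Our results are the following.

\begin{thm}\label{thm1}
Under hypothesis {\bf (H)} the chain \eqref{chain} has a nonzero invariant
Radon measure $\nu$, and every invariant Radon measure is a multiple of $\nu$.
\end{thm}

\begin{thm}\label{thm2}
Under hypothesis {\bf (H)} we have $1\le p<\infty$, and there are
$C_+>0$ and $\delta>0$ such that
$$
\nu\big(x:\ |x|\le z\big)=C_+(\log z)^p+O\big((\log z)^{p-\delta}\big)
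\qquad\text{as }z\to\infty .
$$
\end{thm}

Here are some values of $p$.
\begin{itemize}
\item For strongly irreducible matrices there is only one chain, and $p=1$.
\item Let $A_1=\mathrm{diag}(a_1,a_2)$ with $a_i>0$, where the $\log a_i$ are
centered, nonconstant, and have correlation $\rho\in(-1,1)$. Then $\tau$ is the
exit time from a wedge, and $p=\pi/\arccos(-\rho)$ by \cite{S}. So every real
$p>1$ occurs in dimension two.
\item Let $A_1$ be upper triangular of size two, with i.i.d.\ positive diagonal
entries whose logarithms are centered and nonconstant. If the matrices can be
simultaneously diagonalized, then $p=2$. Otherwise $(1,2)$ is a chain. By
Pitman's theorem $\tau$ is then the exit time of a Brownian motion in $\R^4$
from a circular cone of half-angle $\pi/4$, and $p=3$.
\end{itemize}
The theorems do not supersede the finer results known for special classes of
matrices. We do not describe the angular distribution of $\nu$ at infinity, and
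our moment condition is stronger than that of \cite{BBE}.

\medskip

In Section \ref{s-bounds} we estimate products of matrices. The main difficulty
is that in a reducible product the contributions of different blocks can
cancel. Theorem \ref{thm-growth} shows that they do not, up to a factor
$\exp(n^\eps)$ and with probability $1-O(n^{-r})$ for every $r$. Its proof is
given in Appendix \ref{s-app}.

In Section \ref{s-lpp} we deduce that the chain is governed by a last passage
process, and we construct a homogeneous harmonic function $u$ for the Brownian
version of that process. In Section \ref{s-ex} the measure $\nu$ is obtained as
the limit of the laws of $R_n0$ weighted by $u$. Section \ref{s-un} shows that
every nonzero invariant Radon measure dominates a multiple of $\nu$. This gives
uniqueness with no appeal to recurrence.

Several ideas come from earlier work. Correcting a Brownian harmonic function
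scale by scale is the method of Denisov and Wachtel \cite{DW} for random walks
in cones. The link between Brownian last passage, Weyl chambers and matrices
goes back to \cite{BJ,OY}. The dependence of recurrence on a wedge exponent was
found by Peign\'e and Woess \cite{PW} for queueing processes. The weights used
to construct $u$ imitate those of Patterson \cite{P}.

\section{Upper and lower bounds for the products}\label{s-bounds}

\subsection{A reduction}\label{s-red}
Let $G$ be the Zariski closure of the linear parts of $\Gamma$. It is a group,
and its Zariski identity component $G^0$ is normal of finite index. Let
$\sigma$ be the first $n\ge1$ with $\Lambda_n\in G^0$, and let $\mu_0$ be the
law of $R_\sigma$.

The measure $\mu_0$ satisfies {\bf (H)}. Indeed, $\sigma$ has an exponential
tail, so $\mu_0$ has small moments and exponent $\lambda\E\sigma=0$. Every
contraction of $\Gamma$ has a power with linear part in $G^0$. Hence an affine
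subspace invariant for $\mu_0$ contains the fixed points of all contractions of
$\Gamma$. These points span a $\Gamma$-invariant affine subspace, that is
$\R^d$. To see the invariance, let $c$ be a contraction with fixed point $x_c$.
Then $gc^n$ is a contraction for large $n$, and its fixed point tends to
$gx_c$.

The linear parts of the semigroup of $\mu_0$ are Zariski dense in $G^0$. We
define $\cA$, $\cC$ and $p$ by means of $\mu_0$. Put
$$
\mu_1=\big(\tfrac12\delta_{\mathrm{id}}+\tfrac12\mu_0\big)^{*m},
$$
where $m$ is so large that the support of $\mu_1$ spans $\cA$. This measure
also satisfies {\bf (H)}. It has the same algebra, and its matrix $\Phi$ is
multiplied by $m/2$, so it has the same $p$. Until Section \ref{s-gen} we
replace $\mu$ by $\mu_1$. Thus we assume that
\begin{equation}\label{red}
\text{each $V_j$ is strongly irreducible, and the support of $\mu$ spans $\cA$.}
\end{equation}
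The first property holds because an irreducible representation of a Zariski
connected group is strongly irreducible.

\medskip

Modules are finite dimensional. They and $\cA$ carry fixed Euclidean norms. Let
$\cF_n$ be the $\sigma$-field of $g_1,\dots,g_n$. The variables
$\zeta_k=\log(\|g_k\|+\|g_k^{-1}\|)$ have an exponential moment. The letters
$C,c$ denote positive constants, $\eps>0$ is arbitrarily small, and all three
may change from line to line.

An event depending on $n$ holds \emph{with overwhelming probability} (w.o.p.)
if it fails with probability $O(n^{-r})$ for every $r$. This is required
uniformly in the other parameters, in particular in starting points. The
property is preserved by intersections of polynomially many events. For
instance $\max_{k\le n}\zeta_k\le n^\eps$ w.o.p.

In this section and in the appendix we use the left products
$$
\Pi(k,l)=g_l\cdots g_{k+1},\qquad Y_j(k,l)=\log\|\Pi(k,l)\|_j .
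$$
Let $Y$ be the vector of the $Y_j$ with $j$ critical.

\subsection{Simple modules}
Write $i\sim j$ if $i,j$ are critical and $\beta_i-\beta_j$ has variance zero.

\begin{lem}\label{l-irr}
\begin{enumerate}
\item[(a)] For a unit vector $v\in V_j$,
$$
\P\big(\log|\Pi(0,n)v|\le Y_j(0,n)-s\big)\le C\e^{-cs}.
$$
The defects $Y_j(k,l)+Y_j(l,m)-Y_j(k,m)\ge0$ have uniformly exponential tails.
\item[(b)] $Y_j(0,n)-n\lambda_j$ stays within a bounded distance of a
martingale with increments $O(\zeta_n)$.
\item[(c)] The covariance matrix of $Y(0,n)$ is $n\Phi+O(\sqrt n)$. There is
$\delta_0>0$ such that $g_1,\dots,g_n$ can be coupled with $\beta$ so that,
outside an event of probability $Cn^{-\delta_0}$,
$$
|Y(k,l)-\beta(l)+\beta(k)|\le n^{1/2-\delta_0}\qquad(k\le l\le n).
$$
\item[(d)] If $i\sim j$, then w.o.p.\ $|Y_i(k,l)-Y_j(k,l)|\le n^\eps$ for all
$k\le l\le n$.
\item[(e)] The range of $\Phi$ contains a vector $v$ with $v_i\le-1$ for all
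$i\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
We use two known facts. First, there are $r\ge1$ and an invariant subspace
$U\subset\bigwedge^rV_j^*$ on which the transposed action is strongly
irreducible and proximal, and $\|g^*\|_U\ge c\|g\|_j^r$ for $g\in\Gamma$
\cite[Lemma 4.36]{BQ}. (The subquotient constructed there can be taken to be a
subspace, as exterior powers of a semisimple real representation are
semisimple.) Second, by Guivarc'h's theorem \cite[Theorem 14.1]{BQ}, the
stationary probability $\eta$ on the projective space of $U$ satisfies
\begin{equation}\label{holder}
\eta\big(\omega:\ |\varphi(\omega)|\le s|\omega|\big)\le Cs^c
\end{equation}
for every linear form $\varphi$ of norm one on $U$.

(a) Let $\omega$ be a unit vector with direction distributed as $\eta$,
independent of $\Pi=\Pi(0,n)$. The direction of $\Pi^*\omega$ also has law
$\eta$. The interior product $\iota_v$ has norm at least $c$ on $U$, because
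the $v$ with $\iota_vU=0$ form a proper invariant subspace of $V_j$. Apply
\eqref{holder} twice. Outside an event of probability $C\e^{-cs}$,
$$
c\,\e^{-2s}\|\Pi\|_j^r\le\e^{-s}|\Pi^*\omega|\le C|\iota_v\Pi^*\omega|
\le C\|\Pi\|_j^{r-1}|\Pi v| .
$$
This is the first assertion. For the second, apply it to $\Pi(l,m)$ and to the
image under $\Pi(k,l)$ of a most expanded vector.

(b) Put $M(g)=r^{-1}\int\log(|g^*\omega|/|\omega|)\,\eta(d\omega)$. By
\eqref{holder}, $|M(g)-\log\|g\|_j|\le C$ on $\Gamma$. By stationarity,
$\E M(g_1g)-M(g)$ is a constant, which must be $\lambda_j$.

(c) Let $Z$ be a linear combination of the coordinates of $Y$, centered by
subtracting its mean. The means are bounded by (b). Split $[0,n]$ into $m$
intervals $J_h$, and merge neighbors in pairs until one interval is left. The
defects created at a given stage are independent. So by (a), for every $r$,
\begin{equation}\label{merge}
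\Big\|Z(0,n)-\sum_hZ(J_h)\Big\|_r\le C_r\sqrt m .
\end{equation}
For $s_n=\|Z(0,n)\|_2$ this gives $|s_{mn}-\sqrt m\,s_n|\le C\sqrt m$. Hence
$s_n/\sqrt n$ has a limit $s$, and $|s_n-s\sqrt n|\le C$. This proves the
assertion about the covariance.

Now split $[0,\ell]$ into intervals of length $\lfloor\sqrt\ell\rfloor$ and a
remainder. By \eqref{merge} and Lindeberg's replacement argument with third
moments, the Wasserstein distance between the law of $Y(0,\ell)/\sqrt\ell$ and
$N(0,\Phi)$ is $O(\ell^{-\delta_1})$ for some $\delta_1>0$. Cut $[0,n]$ into
$\lceil n^a\rceil$ blocks of almost equal length, and couple each block with
the corresponding Brownian increment. For small $a$ the sum of the errors and
of the defects has mean $O(n^{1/2-\delta_1/2})$. Inside a block both processes
are $O(n^{1/2-a/3})$ w.o.p. Markov's inequality completes the proof of (c).

(d) Take $Z$ to be the centered $Y_i-Y_j$, so that $s_n\le C$. Let
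$\rho(n)=\max_{k\le n}\|Z(0,k)\|_r$. Rosenthal's inequality and \eqref{merge}
give
$$
\rho(mn)\le C_r\big(\sqrt m+m^{1/r}\rho(n)\big).
$$
With $m$ fixed and large we obtain $\rho(n)=O(n^{2/r})$. As $r$ is arbitrary,
(d) follows.

(e) Let $(c_i)_{i\in I}$ be nonnegative and not all zero. The sum
$\sum c_i\log\|g\|_i$ tends to $-\infty$ along the powers of a contraction. By
subadditivity and (b), there is $k$ such that the martingale attached to
$\sum c_iY_i(0,n)$ decreases by at least $1$ in $k$ steps with conditional
probability at least $c$. Its variance therefore grows linearly, and
$\sum c_i\beta_i$ is nondegenerate. So the range of $\Phi$, projected to
$\R^I$, is orthogonal to no nonzero nonnegative vector. By separation it meets
the open negative orthant.
\end{proof}

By (b) and Burkholder's inequality, w.o.p.
\begin{equation}\label{fluct}
|Y_j(k,l)-\lambda_j(l-k)|\le n^\eps\sqrt{l-k+1}\qquad(k\le l\le n).
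\end{equation}

\subsection{General modules}

\begin{lem}\label{l-up}
Let $E$ be an $\cA$-module. W.o.p., for all $k\le l\le n$,
$$
\log\|\Pi(k,l)\|_E\le n^\eps+\max\sum_{h=1}^mY_{j_h}(k_{h-1},k_h).
$$
The maximum is over $m\le d+1$, over $k=k_0\le\dots\le k_m=l$, and over the
sequences with $e_{j_m}\cA\cdots\cA e_{j_1}E\neq\{0\}$.
\end{lem}

\begin{proof}
Write each $g_k$ as the sum of its components in $\mathfrak s$ and
$\mathfrak r$, and expand the product. As $\mathfrak r^{d+1}=0$, there are
$O(n^d)$ nonzero terms, each with at most $d$ factors from $\mathfrak r$. The
projection $\pi:\cA\to\mathfrak s$ is multiplicative. Between two factors from
$\mathfrak r$ we thus find a product $\pi(\Pi)=\sum_je_j\pi(\Pi)e_j$, and
$|e_j\pi(\Pi)e_j|\le C\|\Pi\|_j$. The remaining single letters contribute
$\exp O(\max\zeta_k)$.
\end{proof}

Combining this with Lemma \ref{l-irr} (a), (b) and \eqref{fluct}, we obtain
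three facts.
\begin{itemize}
\item The variables $n^{-1/2}\max_{k\le l\le n}\log^+\|\Pi(k,l)\|_E$ are tight.
\item They are at most $n^\eps$ w.o.p.
\item If $E$ has no critical composition factor, then
$\|\Pi(0,n)\|_E\le\e^{-cn}$ w.o.p.
\end{itemize}

For the lower bound, define a seminorm on $E$ by
$$
N_j(x)=\max_{a\in\cA,\ |a|\le1}|e_jax| .
$$
Its kernel is the largest submodule in which $V_j$ does not occur as a
composition factor. The next result is the main estimate of the paper.

\begin{thm}\label{thm-growth}
Let $E$ be an $\cA$-module, let $i$ be critical and let $\eps>0$. For $x\in E$
put $x_k=\Pi(0,k)x$. Then w.o.p., uniformly in $x$,
$$
N_i(x_l)\ge N_i(x_k)\exp\big(Y_i(k,l)-n^\eps\big)\qquad(k\le l\le n).
$$
\end{thm}

The proof is in Appendix \ref{s-app}.

\section{The last passage process and its harmonic function}\label{s-lpp}

\subsection{Comparison with the affine recursion}
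On $\R^\cC$ we use the supremum norm and the coordinatewise order. We write
$\max\by$ for the largest coordinate, and $\by+a$ for the result of adding the
number $a$ to every coordinate. For $\by\in\R^\cC$ and a path
$w:[0,\infty)\to\R^I$ define $\bT^\by[w](t)\in\R^\cC$ by
$$
T^\by_\bi[w](t)=\max_{1\le l\le m}\Big\{y_{(i_1,\dots,i_l)}+
\max_{0=t_{l-1}\le\dots\le t_m=t}\
\sum_{h=l}^m\big(w_{i_h}(t_h)-w_{i_h}(t_{h-1})\big)\Big\}.
$$
This is a flow: after time $s$ it evolves by the same rule, from the state
$\bT^\by[w](s)$ and along the shifted path. It is nondecreasing in $\by$,
commutes with adding a number to $\by$, and is homogeneous of degree one in
$(\by,w)$. It is $1$-Lipschitz in $\by$ and $2d$-Lipschitz in $w$.

Reversing $g_1,\dots,g_n$ does not change their law. So the results of Section
\ref{s-bounds} hold also for the right products $g_{k+1}\cdots g_l$, and in
Sections \ref{s-lpp}--\ref{s-un} the letter $Y$ refers to these. Put
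$S_i(t)=\log\|R_{\lfloor t\rfloor}\|_i$ for $i\in I$, and
$$
\bT(t)=\bT^0[S](t),\qquad T(t)=\max\bT(t),\qquad D_n=\max_{k\le n}T(k),
\qquad Z_n=R_n0 .
$$
By \eqref{fluct}, $\max_{k\le n}|\bT(k)|\le n^{1/2+\eps}$ w.o.p. By Lemma
\ref{l-irr} (b), all moments of $\max_{k\le n}|\bT(k)|/\sqrt n$ are bounded.
For $x\in\R^d$ let $N(x)=\max_{i\in I}N_i((x,0))$.

\begin{prop}\label{p-comp}
W.o.p., for all $m\le k\le n$,
\begin{equation}\label{upper}
\|\Lambda_k\|\le\exp\big(T(k)+n^\eps\big),\qquad
|Z_k-Z_m|\le\exp\Big(\max_{m\le l\le k}T(l)+n^\eps\Big).
\end{equation}
Moreover, w.o.p., uniformly in $x\in\R^d$,
\begin{equation}\label{lower}
\log(1+|R_nx|)\ge\max\big\{D_n,\ \log N(x)-|\bT(n)|\big\}-n^\eps .
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{l-up} with $E=V$. By \eqref{fluct}, w.o.p.\
$Y_j(k,l)\le Y_i(k,l)+n^\eps$ whenever $j$ is not critical and $i\in I$. So we
may replace each noncritical index by a neighboring critical one, or by any
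$i\in I$ if the sequence has no critical index. After merging equal neighbors
we obtain a chain. By Lemma \ref{l-irr} (a) we may then replace $Y(k,l)$ by
$S(l)-S(k)$. This proves the first bound in \eqref{upper}. The second follows
from $Z_k-Z_m=\sum_{l=m}^{k-1}\Lambda_lB_{l+1}$.

For a chain $\bi$ define a seminorm on $\R^{d+1}$ by
$$
N_\bi(v)=\max_{|a_1|,\dots,|a_m|\le1}|e_{i_1}a_1e_{i_2}a_2\cdots e_{i_m}a_mv| .
$$
Its kernel is a submodule. On the quotient by this kernel, $N_\bi$ is a norm,
and so is the seminorm $N_{i_m}$ of the quotient module, because $e_{i_m}$ is
idempotent. Hence Theorem \ref{thm-growth} holds for $N_\bi$, with $Y_{i_m}$ in
the exponent. Also $N_{(i_1,\dots,i_{m-1})}\ge cN_\bi$.

The powers of a contraction converge to a constant map, and the orbit of its
fixed point spans $\R^d$ affinely. So $\cA$ contains all the maps
$(x,s)\mapsto s(z,1)$ with $z\in\R^d$. It follows that, uniformly in $x$,
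$$
N_\bi((x,1))\ge c\quad(\bi\in\cC),\qquad
N_i((x,1))\ge cN_i((x,0))\quad(i\in I).
$$

Let $v_k=g_{k+1}\cdots g_n(x,1)$, and let $0=k_0\le\dots\le k_m\le n$. Start
from $N_\bi(v_{k_m})\ge c$. Apply Theorem \ref{thm-growth} on
$[k_{h-1},k_h]$ to the seminorm $N_{(i_1,\dots,i_h)}$, for $h=m,\dots,1$. We
get
$$
\log|v_0|\ge\sum_hY_{i_h}(k_{h-1},k_h)-n^\eps .
$$
W.o.p.\ this holds for all choices at once, which gives the bound by $D_n$. The
other bound in \eqref{lower} is Theorem \ref{thm-growth} on $[0,n]$, since
$S_i(n)\ge-|\bT(n)|$.
\end{proof}

\subsection{The Brownian process}
Let $\tau_\by=\inf\{t:\ \max\bT^\by[\beta](t)\ge0\}$. The time $\tau$ in
\eqref{def-p} is $\tau_{-\one}$, where $\one=(1,\dots,1)$. Define the killed
semigroup
$$
Q_s\Psi(\by)=\E\big[\Psi(\bT^\by[\beta](s));\ \tau_\by>s\big].
$$
We have $T^\by_\bi[\beta](t)\ge y_\bi+\beta_{i_m}(t)$, and $\beta_{i_m}$ is
nondegenerate by Lemma \ref{l-irr} (e). Hence
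\begin{equation}\label{ruin}
\P(\tau_\by>s)\le C|\max\by|/\sqrt s ,
\end{equation}
and so $p\ge1$.

Let $v$ be as in Lemma \ref{l-irr} (e). With positive probability $\beta$ stays
within $1/(4d)$ of the path $s\mapsto sv$ on $[0,3]$. On this event a process
started with $\max\by\le-1$ survives until time $3$, and its maximal coordinate
is then at most $-2$. By scaling and the Markov property,
$\P(\tau>4^k-1)\ge c^k$. Thus $p<\infty$. By the definition of $p$ and scaling,
\begin{equation}\label{bsurv}
\P(\tau_{-t\one}>n)\le C(t/\sqrt n)^{p-\eps}.
\end{equation}

\begin{prop}\label{p-harm}
There is a nonincreasing function $u\ge0$ on $\R^\cC$, positively homogeneous
of degree $p$, such that $Q_su=u$ for all $s>0$. It vanishes when
$\max\by\ge0$, and $|\max\by|^p\le u(\by)\le|\by|^p$ otherwise. Moreover
\begin{equation}\label{uhol}
|u(\by)-u(\by')|\le C|\by-\by'|^{1/4}\big(|\by|+|\by'|\big)^{p-1/4}.
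\end{equation}
\end{prop}

\begin{proof}
Fix $\theta\in(0,1/2)$. Since $\E\tau^{s/2}=\infty$ for $s>p$, there is $R$
with $R^\theta\ge1/\theta$ and $\P(\tau>R)\ge R^{-p/2-\theta/2}$. The function
$$
w(t)=t^{p/2}\e^{-\theta|\log(t/R)|}
$$
is increasing, and $R^{-\theta/2}\le\E w(\tau)<\infty$. As
$w(t)\le R^{-\theta}t^{p/2+\theta}$, the ratio $w/\E w(\tau)$ tends to zero
uniformly on bounded sets when $\theta\to0$.

Put $u_\theta(\by)=\E w(\tau_\by)/\E w(\tau)$. This function is nonincreasing
and $u_\theta(-\one)=1$. By Brownian scaling,
$$
a^{p-2\theta}u_\theta(\by)\le u_\theta(a\by)\le a^{p+2\theta}u_\theta(\by)
\qquad(a\ge1).
$$
So the functions $u_\theta$ are locally bounded and equicontinuous on the open
negative orthant. Let $u$ be a limit point as $\theta\to0$. It is nonincreasing
and homogeneous, and the two bounds on $u$ follow from $u(-\one)=1$.

By the Markov property,
$Q_su_\theta(\by)=\E[w(\tau_\by-s);\,\tau_\by>s]/\E w(\tau)$. Bounded values of
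$\tau_\by$ contribute nothing in the limit, and $w(t-s)/w(t)\to1$ as
$t\to\infty$, uniformly in $\theta$. Dominated convergence gives $Q_su=u$.

For \eqref{uhol} we may assume $|\by|,|\by'|\le1$ and $|\by-\by'|=h\le1/4$. By
$u=Q_1u$, the Cauchy--Schwarz inequality and \eqref{ruin}, we have
$u(\by)\le C|\max\by|^{1/2}$. This settles the case $\max\by\ge-2\sqrt h$.
Otherwise $(1+\sqrt h)\by\le\by'\le(1-\sqrt h)\by$, and we use monotonicity and
homogeneity.
\end{proof}

\subsection{Probability of survival}
Let $m\le n$. By Lemma \ref{l-irr} (a) and (c), after decreasing $\delta_0$ we
can couple $g_{m+1},\dots,g_n$ with a Brownian motion $\beta$, independent of
$\cF_m$, so that
\begin{equation}\label{couple}
\big|\bT(m+s)-\bT^{\bT(m)}[\beta](s)\big|\le n^{1/2-\delta_0}
\qquad(0\le s\le n-m).
\end{equation}
This holds w.o.p.\ outside an event which is independent of $\cF_m$ and has
probability $O(n^{-\delta_0})$. We may assume $\delta_0\le1/4$, and we fix
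$$
\gamma=\delta_0/(2p).
$$

\begin{lem}\label{l-surv}
For $t\ge1$,
\begin{equation}\label{surv}
\P(D_n\le t)\le Ct^pn^{-p/2+\eps}.
\end{equation}
Fix $K\ge2$, let $n\le n'\le Kn$ and put $H=\max_{n\le k\le n'}T(k)$. Then
\begin{equation}\label{layer}
\P\big(D_{\lfloor n/2\rfloor}\le t,\ |H|\le2n^{1/2-\gamma}\big)
\le Ct^pn^{-p/2-\gamma+\eps}.
\end{equation}
\end{lem}

\begin{proof}
Let $t^2\le m\le n\le m^{1+2\gamma}$. Then $n^{1/2-\delta_0}\le\sqrt m$ and
$n^{-\delta_0}\le(m/n)^{p/2}$. W.o.p.\ $|\bT(m)|\le m^{1/2+\eps}$. If in
addition \eqref{couple} holds and $D_n\le t$, then $\max\bT^0[\beta]$ stays
below $4m^{1/2+\eps}$ up to time $n-m$. By \eqref{bsurv},
$$
n^{p/2}\,\P(D_n\le t)\le Cn^{\eps}\,m^{p/2}\,\P(D_m\le t)+C .
$$
Iterate this, starting from $m$ of order $t^2$ and raising $m$ to the power
$1+2\gamma$ at each step. There are $O(\log\log n)$ steps, and the logarithms
of the successive times add up to $O(\log n)$. This proves \eqref{surv}.

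For \eqref{layer}, condition on $\cF_m$ with $m=\lfloor n/2\rfloor$, and let
$H^\beta$ be the Brownian counterpart of $H$ in \eqref{couple}. Let $v$ be as
in Lemma \ref{l-irr} (e). Add to $\beta$ the drift $hv/(n-m)$ on $[0,n-m]$.
This lowers $H^\beta$ by at least $h$. By the Cameron--Martin formula it
changes the law of $\beta$ by $O(h/\sqrt n)$ in total variation. So $H^\beta$
falls in a given interval of length $h$ with probability $O(h/\sqrt n)$. Take
$h$ of order $n^{1/2-\gamma}$, and use \eqref{couple} and \eqref{surv}.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2} -- existence of the
limit}\label{s-ex}

We shall obtain $\nu$ as the limit of the finite measures
$$
\nu_n(\phi)=\E\big[\phi(Z_n)\,u(\bT(n))\big].
$$
Let $\BB(z)$ be the closed ball of radius $z$ about the origin. Let
$\mathcal L_t$ be the set of $1$-Lipschitz functions $\phi:\R^d\to[0,1]$ that
vanish outside $\BB(\e^t)$. The following lemma passes from one time scale to
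the next.

\begin{lem}\label{l-step}
Fix $K\ge2$ and a nonincreasing function $\Psi\ge0$ on $\R^\cC$ of polynomial
growth. Let $2n\le n'\le Kn$, let $1\le t\le n^{1/2-\gamma}$ and let
$\phi\in\mathcal L_t$. Put $s=n'/n-1$, $\by_n=\bT(n)/\sqrt n$ and
$\kappa=2Kn^{-\delta_0}$. Then
\begin{align*}
\E\big[\phi(Z_{n'})\Psi(\bT(n')/\sqrt n)\big]
&\le\E\big[\phi(Z_n)\,Q_s\Psi(\by_n-\kappa)\big]+Ct^pn^{-p/2-\gamma/2},\\
\E\big[\phi(Z_{n'})\Psi(\bT(n')/\sqrt n)\big]
&\ge\E\big[\phi(Z_n)\,Q_s\Psi(\by_n+\kappa)\big]-Ct^pn^{-p/2-\gamma/2}.
\end{align*}
\end{lem}

\begin{proof}
All values of $\Psi$ that occur are bounded in $L^2$ and are at most $n^\eps$
w.o.p. We may therefore work on any event of overwhelming probability. By
\eqref{lower}, both $\phi(Z_n)$ and $\phi(Z_{n'})$ then vanish unless
$D_n\le t+n^\eps$.

Let $H$ be as in Lemma \ref{l-surv}. If $H>2n^{1/2-\gamma}$, then
$\phi(Z_{n'})=0$ by \eqref{lower}. If $H<-2n^{1/2-\gamma}$, then
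$|\phi(Z_{n'})-\phi(Z_n)|\le\exp(-n^{1/4})$ by \eqref{upper}. The remaining
case is covered by \eqref{layer}. So, within the stated error, $\phi(Z_{n'})$
can be replaced by $\phi(Z_n)1_{\{H<0\}}$.

Now apply \eqref{couple} on $[n,n']$ and rescale. By monotonicity,
$\Psi(\bT(n')/\sqrt n)1_{\{H<0\}}$ lies between the corresponding Brownian
quantities for the starting points $\by_n+\kappa$ and $\by_n-\kappa$. The
exceptional event is independent of $\cF_n$. By \eqref{surv} it contributes
$O(t^pn^{-p/2-\delta_0+\eps})$.
\end{proof}

\begin{prop}\label{p-ex}
The measures $\nu_n$ converge vaguely to an invariant Radon measure $\nu$, and
$\nu(\BB(\e^t))=t^p+O(t^{p-\gamma/4})$.
\end{prop}

\begin{proof}
{\bf Step 1. Convergence.} Apply Lemma \ref{l-step} with $\Psi=u$ and $K=4$,
and multiply by $n^{p/2}$. We have $Q_su=u$. By \eqref{uhol}, \eqref{lower} and
\eqref{surv}, the shift by $\kappa$ costs $O(t^pn^{-\delta_0/4+\eps})$. Hence
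\begin{equation}\label{cauchy}
|\nu_{n'}(\phi)-\nu_n(\phi)|\le Ct^pn^{-\gamma/4}
\qquad(\phi\in\mathcal L_t,\ 1\le t\le n^{1/2-\gamma})
\end{equation}
for $2n\le n'\le4n$. Summing a geometric series extends this to all $n'\ge2n$.
So $\nu_n$ converges vaguely to a Radon measure $\nu$.

\medskip

{\bf Step 2. Growth.} Choose $\phi_t\in\mathcal L_t$ equal to $1$ on
$\BB(\e^t-1)$. Let $n=n_t$ be the least integer with $t\le n^{1/2-\gamma}$, and
put $t_\pm=t\pm3n^{1/2-\delta_0}$. Use Proposition \ref{p-comp} and
\eqref{couple} with $m=0$. Outside an event of probability $O(n^{-\delta_0})$,
$$
1_{\{\tau_{-t_-\one}>n\}}\le\phi_t(Z_n)\le1_{\{\tau_{-t_+\one}>n\}} .
$$
The exceptional event contributes $O(n^{p/2-\delta_0+\eps})$ to
$\nu_n(\phi_t)$. This is $O(t^pn^{-\delta_0/2+\eps})$ by the choice of
$\gamma$.

Outside that event, \eqref{uhol} shows that w.o.p.\ $u(\bT(n))$ differs from
$u(\bT^{-t_\pm\one}[\beta](n))$ by $O(n^{p/2-\gamma/4+\eps})$. By \eqref{bsurv}
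this difference contributes $O(t^pn^{-\gamma/4+\eps})$. Finally
$$
\E\big[u(\bT^{-t_\pm\one}[\beta](n));\ \tau_{-t_\pm\one}>n\big]
=Q_nu(-t_\pm\one)=t_\pm^p .
$$
Thus $\nu_n(\phi_t)=t^p(1+O(n^{-\gamma/8}))$. Since $n\ge t^2$, the estimate of
$\nu(\BB(\e^t))$ follows from \eqref{cauchy}.

\medskip

{\bf Step 3. Invariance.} For $n\ge2n_t$ we have just seen that
$\nu_n(\phi_t)\le Ct^p$. For smaller $n$ the total mass of $\nu_n$ is
$O(n^{p/2})=O(t^{2p})$. So $\nu_n(\BB(\e^t))\le Ct^{2p}$ for all $n$ and all
$t\ge1$.

Let $\phi$ be continuous with compact support, and put
$P\phi(x)=\E\phi(g_1x)$. This function is continuous, and it is $O(|x|^{-c})$
by the moment assumption. Hence $\nu_n(P\phi)\to\nu(P\phi)$.

Let $\bT'$ be built from $g_2,g_3,\dots$ in the same way as $\bT$ is built from
$g_1,g_2,\dots$. Then $|\bT(n+1)-\bT'(n)|\le C\zeta_1$, and
$$
\nu_{n+1}(\phi)-\nu_n(P\phi)
=\E\big[\phi(Z_{n+1})\big(u(\bT(n+1))-u(\bT'(n))\big)\big].
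$$
By \eqref{uhol}, \eqref{lower} and \eqref{surv}, this is $O(n^{-1/8+\eps})$.
Therefore $\nu(\phi)=\nu(P\phi)$.
\end{proof}

\section{Uniqueness of the invariant measure}\label{s-un}

\subsection{Comparison of an invariant measure with $\nu$}
We first remove the factor $n^\eps$ from \eqref{surv}, in the form in which we
need it. Let $\by^-$ be the negative part of $\by$, and from now on put
$$
\Psi(\by)=1+|\by^-|^{p+1}.
$$

\begin{lem}\label{l-sharp}
There are an integer $K\ge2$ and constants $C,\eta>0$ with the following
property. For every Lipschitz function $\phi\ge0$ with compact support, as
$n\to\infty$ along the powers of $K$,
\begin{gather}
\limsup\ n^{p/2}\,\E\big[\phi(Z_n)\Psi(\bT(n)/\sqrt n)\big]\le C\nu(\phi),
\label{sharp1}\\
\nu(\phi)\le C\liminf\ n^{p/2}\,\E\big[\phi(Z_n);\ T(n)\le-\eta\sqrt n\big].
\label{sharp2}
\end{gather}
\end{lem}

\begin{proof}
Put $\Psi_K(\by)=K^{p/2}\Psi(\by/\sqrt K)$. We claim that for large $K$
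\begin{equation}\label{lyap}
Q_{K-1}\Psi_K\le\tfrac14\Psi+Cu .
\end{equation}
The left side vanishes if $\max\by\ge0$. Otherwise it is at most
$C_0(K^{p/2}+K^{-1/2}|\by|^{p+1})$, with $C_0$ independent of $K$. Fix $K$, and
then $M$, so that this is at most $\frac14\Psi(\by)$ for $|\by|\ge M$. If
$|\by|\le M$ and $|\max\by|$ is small, the left side is at most $\frac14$ by
\eqref{ruin} and the Cauchy--Schwarz inequality. For the remaining $\by$ it is
bounded, while $u(\by)\ge|\max\by|^p\ge c$. This proves \eqref{lyap}.

Let $a_n$ be the expression under the $\limsup$ in \eqref{sharp1}. A multiple
of $\phi$ belongs to some $\mathcal L_t$. Lemma \ref{l-step} for $\Psi_K$,
together with \eqref{lyap} and \eqref{uhol}, gives
$$
a_{Kn}\le\tfrac12a_n+C\nu_n(\phi)+o(1).
$$
This implies \eqref{sharp1}.

By Proposition \ref{p-harm}, for every $\theta>0$ there are $\eta$ and
$C_\theta$ such that
$$
u(\by)\le\theta\Psi(\by)+C_\theta1_{\{\max\by\le-\eta\}} .
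$$
Insert this in the definition of $\nu_n(\phi)$, use \eqref{sharp1}, and take
$\theta$ small. We get \eqref{sharp2}.
\end{proof}

For a Radon measure $\nu'$ on $\R^d$ put
$$
f(t)=\nu'(\BB(\e^t)),\qquad \ell=\limsup_{t\to\infty}f(t)/t^p .
$$

\begin{prop}\label{p-dom}
If $\mu*\nu'\le\nu'$, then $\ell<\infty$ and $\nu'\ge c\,\ell\,\nu$.
\end{prop}

\begin{proof}
Let $\phi$ be as in Lemma \ref{l-sharp}. Suppose that $T(n)\le-\eta\sqrt n$ and
that \eqref{upper} holds. Then $|R_nx-Z_n|\le\exp(-\eta\sqrt n/4)$ for all
$x\in\BB(\exp(\eta\sqrt n/2))$. Hence
$$
\nu'(\phi)\ge\E\int\phi(R_nx)\,\nu'(dx)\ge f(\eta\sqrt n/2)
\Big(\E\big[\phi(Z_n);\ T(n)\le-\eta\sqrt n\big]-o(n^{-p/2})\Big).
$$
As $f$ is monotone, the upper limit of $f(\eta\sqrt n/2)\,n^{-p/2}$ along the
powers of $K$ is at least $c\ell$. By \eqref{sharp2} we get
$\nu'(\phi)\ge c\ell\nu(\phi)$ whenever $\nu(\phi)>0$. Both assertions follow.
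\end{proof}

\begin{prop}\label{p-pos}
If $\nu'$ is invariant and nonzero, then $\ell>0$.
\end{prop}

\begin{proof}
Fix a ball $\BB$ with $\nu'(\BB)>0$. By invariance, $\nu'(R_n^{-1}\BB)$ is a
martingale. So there is a finite nonzero measure $\Q$ on sequences $(g_k)$
whose density on $\cF_n$ is $\nu'(R_n^{-1}\BB)$.

\medskip

{\bf Step 1.} We claim that for every $r$ and every $\cF_n$-measurable $F$ with
$0\le F\le1$,
\begin{equation}\label{Q}
\int F\,d\Q\le C(\ell+o(1))\,n^{p/2}\,
\E\big[F\,\Psi(\bT(n)/\sqrt n);\ D_n\le n^\eps\big]+O(n^{-r}).
\end{equation}
The left side equals $\int\E[F;\,R_nx\in\BB]\,\nu'(dx)$. By Proposition
\ref{p-dom}, $f(t)=O(t^p)$. By the moment assumption there is $C_0$ such that
$\P(R_nx\in\BB)\le|x|^{-c}$ for $|x|>\e^{C_0n}$. These $x$ therefore contribute
$O(n^{-r})$.

The other $x$ have total mass $O(n^p)$, so we may assume that \eqref{lower}
holds. Then $R_nx\in\BB$ forces $D_n\le n^\eps$ and
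$\log N(x)\le|\bT(n)|+\sqrt n$. It remains to show that for $s\ge\sqrt n$
\begin{equation}\label{Xs}
\nu'\big(x:\ |x|\le\e^{C_0n},\ N(x)\le\e^s\big)\le2f(Cs).
\end{equation}
The subspace $W=\{N=0\}$ of $\R^d$ is invariant and has no critical composition
factor. We have
$$
|R_kx|\le|Z_k|+C\|\Lambda_k\|N(x)+\|\Lambda_k\|_W\,|x| .
$$
Take $k=C_1n$ with $C_1$ a large integer. By \eqref{upper} and the facts listed
after Lemma \ref{l-up}, with probability at least $1/2$ the map $R_k$ sends the
set in \eqref{Xs} into $\BB(\e^{Cs})$. Invariance of $\nu'$ gives \eqref{Xs},
and \eqref{Q} follows.

\medskip

{\bf Step 2.} By \eqref{Q}, events of $\cF_n$ that hold w.o.p.\ do so also
under $\Q$. By \eqref{Q} at time $2n$ and \eqref{layer},
$$
\Q\Big(\max_{n\le k\le2n}T(k)\ge-n^{1/2-\gamma}\Big)\le Cn^{-\gamma/2}.
$$
Apply the Borel--Cantelli lemma along $n=2^j$. In view of \eqref{upper}, the
sequence $Z_n$ converges $\Q$-almost everywhere. So there is a Lipschitz
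function $0\le\phi\le1$ with compact support such that
$\lim\int\phi(Z_n)\,d\Q>0$. By \eqref{Q} and \eqref{sharp1}, this limit is at
most $C\ell\nu(\phi)$. Hence $\ell>0$.
\end{proof}

Let $\nu'$ be an invariant Radon measure, and let $a$ be the largest number
with $a\nu\le\nu'$. Then $\nu'-a\nu$ is an invariant Radon measure. If it were
nonzero, Propositions \ref{p-dom} and \ref{p-pos} would contradict the
maximality of $a$. Thus $\nu'=a\nu$. With Proposition \ref{p-ex}, this proves
Theorems \ref{thm1} and \ref{thm2} under assumption \eqref{red}.

\subsection{The general case}\label{s-gen}
Let $\mu$ satisfy {\bf (H)}, and let $\sigma$, $\mu_0$, $\mu_1$ be as in
Section \ref{s-red}. Let $\nu$ be the measure constructed for $\mu_1$.

Suppose that $\nu'$ is a $\mu$-invariant Radon measure. For a bounded Borel set
$U$, the sequence $\nu'(R_n^{-1}U)$ is a nonnegative martingale. Stopping it at
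$\sigma$ gives $\mu_0*\nu'\le\nu'$, and hence $\mu_1*\nu'\le\nu'$. By
Proposition \ref{p-dom},
\begin{equation}\label{polylog}
\nu'(g^{-1}U)\le C_U\big(1+\log\|g^{-1}\|\big)^p .
\end{equation}
Since $\sigma$ has an exponential tail,
$\E[\nu'(R_n^{-1}U);\,\sigma>n]\to0$. So $\mu_0*\nu'=\nu'$. Thus $\nu'$ is
$\mu_1$-invariant, and it is a multiple of $\nu$.

It remains to prove existence. The measure $\mu_0*\nu$ is at most $C\nu$, and
it is $\mu_1$-invariant because $\mu_0$ commutes with $\mu_1$. So
$\mu_0*\nu=a\nu$, where $((1+a)/2)^m=1$, that is $a=1$.

Let $\sigma'$ be the first $n\ge1$ with $A_n\cdots A_1\in G^0$. A word whose
product lies in $G^0$ has a proper prefix with product in $G^0$ if and only if
it has such a proper suffix. Hence $g_{\sigma'}\cdots g_1$ has law $\mu_0$. The
measure
$$
\tilde\nu=\E\sum_{n=0}^{\sigma'-1}\delta_{g_n\cdots g_1}*\nu
$$
is nonzero, and it is Radon because $\nu$ satisfies \eqref{polylog}. Finally
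$\mu*\tilde\nu=\tilde\nu-\nu+\mu_0*\nu=\tilde\nu$. By the first part,
$\tilde\nu$ is a multiple of $\nu$. This completes the proofs of Theorems
\ref{thm1} and \ref{thm2}. \qed

\appendix
\section{Proof of Theorem \ref{thm-growth}}\label{s-app}

We argue by induction on $\dim E$, for all critical $i$ at once. By the Markov
property and a union bound it is enough to treat $k=0$.

If $N_i$ has a nonzero kernel, we pass to the quotient by it. There both the
old and the new seminorm $N_i$ are norms, and the induction hypothesis applies.
So we assume that $N_i$ is a norm on $E$. Then every simple submodule of $E$ is
isomorphic to $V_i$. For $|x|=1$ we have to prove that w.o.p.
\begin{equation}\label{goal}
\log|x_l|\ge Y_i(0,l)-n^\eps\qquad(l\le n).
\end{equation}

The idea is as follows. While $x_l$ is very close to a simple submodule, it
grows like $Y_i$. At other times it grows at least like some $Y_j$, by
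induction. If $j\not\sim i$, it has in addition a fixed chance to outrun $Y_j$.
This gives $\log|x_l|-Y_i(0,l)$ a positive drift. We begin with the last point.

\begin{lem}\label{l-kick}
Let $|x|=1$. For every critical $j\not\sim i$ and all large $L$, uniformly in
$x$,
\begin{equation}\label{gain}
\P\big(\log|x_L|\ge Y_j(0,L)+\sqrt L\big)\ge c .
\end{equation}
Moreover, with overwhelming probability as $L\to\infty$,
\begin{equation}\label{drop}
\min_{k\le L}\log|x_k|\ge-L^{2/3}.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1.} Fix a composition series $0=E_0\subset\dots\subset E_r=E$ and
numbers $0=K_0<K_1<\dots<K_r$, to be chosen below. Since $N_i$ is a norm, there
is $y=e_ia_0x$ with $|a_0|\le1$ and $|y|\ge c$. Let $h\ge1$ be the first index
for which $\mathrm{dist}(y,E_h)\le\e^{-K_h\sqrt L}$. It depends only on $x$ and
$L$, and $\mathrm{dist}(y,E_{h-1})\ge c\,\e^{-K_{h-1}\sqrt L}$.

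Apply $e_i$ to the point of $E_h$ nearest to $y$. We get $y'\in e_iE_h$ with
$|y-y'|\le C\e^{-K_h\sqrt L}$. For large $L$ the image of $y'$ in $E_h/E_{h-1}$
has norm at least $c\,\e^{-K_{h-1}\sqrt L}$. This image is fixed by $e_i$, so
$E_h/E_{h-1}\cong V_i$. By irreducibility, for every $\Pi\in\cA$,
\begin{equation}\label{insert}
\max_{|a|\le1}|\Pi ax|\ge c\,\e^{-K_{h-1}\sqrt L}\|\Pi\|_i
-C\e^{-K_h\sqrt L}\|\Pi\|_E .
\end{equation}

Take $\Pi=\Pi(1,L)$, which is independent of $g_1$. The support of $\mu$
contains a basis of $\cA$. At one element of this basis the seminorm
$a\mapsto|\Pi ax|$ is comparable to its maximum on the unit ball, and the same
is true in a fixed neighborhood of that element. So, with conditional
probability at least $c$ given $\Pi$, we have $\zeta_1\le C$ and
$|x_L|\ge c\max_{|a|\le1}|\Pi ax|$.

\medskip

{\bf Step 2.} Suppose that $K_{h-1}$ has been chosen. As $j\not\sim i$, Lemma
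\ref{l-irr} (c) shows that the event
$$
Y_i(1,L)-Y_j(1,L)\ge(K_{h-1}+3)\sqrt L
$$
has probability bounded below. By tightness this remains true, for a large
$K'>K_{h-1}$, if we also require $Y_j(1,L)\ge-K'\sqrt L$ and
$\log\|\Pi\|_E\le K'\sqrt L$. Put $K_h=2K'$. On this event the right side of
\eqref{insert} is at least $\exp(Y_j(1,L)+2\sqrt L)$. This proves \eqref{gain}.

\medskip

{\bf Step 3.} Repeat the argument with the event
$\{Y_i(1,L)\ge-K'\sqrt L,\ \log\|\Pi\|_E\le K'\sqrt L\}$ and with
$K_h=K_{h-1}+2K'+1$. It gives $\P(\log|x_L|\ge-C\sqrt L)\ge c$. We have
$|x_L|\le\|\Pi(k,L)\|_E\,|x_k|$. So by tightness there is $K$ such that,
uniformly in $x$,
$$
\P\Big(\min_{k\le L}\log|x_k|\ge-K\sqrt L\Big)\ge c .
$$
Consider the successive times at which $\log|x_k|$ has fallen by more than
$K\sqrt L$ since the previous such time. By the strong Markov property, $m$ of
them occur before time $L$ with probability at most $(1-c)^m$. W.o.p.\ each
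fall is at most $(K+1)\sqrt L$. Taking $m=\lceil L^{1/7}\rceil$ gives
\eqref{drop}.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Fix a simple submodule $F\subset E$. Let $y_k$ be the orthogonal projection of
$x_k$ on $F$, and $\bar x_k$ its image in $E/F$. On $E/F$ put
$\bar N=\max_{j\text{ critical}}N_j$, and let $W$ be the kernel of $\bar N$. It
is a submodule with no critical composition factor.

Let $L=\lceil n^{\eps/6}\rceil$, so that ``overwhelming'' has the same meaning
for $L$ and for $n$. For a suitable constant $c_0\in(0,1/3)$, the following
hold w.o.p.\ for all $k\le l\le n+L^4$ and all critical $j$.
\begin{enumerate}
\item[(i)] The numbers $\log\|g_k^{\pm1}\|$, computed in $E$ or in a simple
module, and all the defects of Lemma \ref{l-irr} (a), are at most $\sqrt L$.
\item[(ii)] $|\Pi(k,l)y_k|\ge|y_k|\exp(Y_i(k,l)-\sqrt L)$.
\item[(iii)] $N_j(\bar x_l)\ge N_j(\bar x_k)\exp(Y_j(k,l)-\sqrt L)$.
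\item[(iv)] $|Y_j(k,l)-Y_i(k,l)|\le L$ if $j\sim i$.
\item[(v)] The numbers $\log(|x_k|/|x_{k+L}|)$, $\log\|\Pi(k,k+L)\|_E$ and
$|Y_j(k,k+L)|$ are at most $L^{2/3}$, and $\|\Pi(k,k+L)\|_W\le\e^{-4c_0L}$.
\end{enumerate}
Indeed, (i), (ii) and (iv) follow from Lemma \ref{l-irr}, and (iii) is the
induction hypothesis. Property (v) follows from \eqref{drop}, \eqref{fluct} and
Lemma \ref{l-up}. In Steps 1 and 2 we assume (i)--(v) and that $n$ is large.
Call a time $k$ \emph{free} if $|\bar x_k|\le\e^{-c_0L}|x_k|$.

\medskip

{\bf Step 1. Free times.} If all times in $[k,l)$ are free, then
\begin{equation}\label{free}
\log|x_l|\ge\log|x_k|+Y_i(k,l)-L .
\end{equation}
To see this, write $y_{m+1}=g_{m+1}y_m+w_m$ for $k\le m<l$. Here $w_m\in F$ and
$|w_m|\le C\e^{\sqrt L-c_0L}|y_m|$. Then
$$
y_l=\Pi(k,l)y_k+\sum_{m=k}^{l-1}\Pi(m+1,l)w_m .
$$
Put $\rho_m=|y_m|\,\e^{-Y_i(k,m)}/|y_k|$. By (i), the norm of the sum is at most
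$$
Cn\,\e^{3\sqrt L-c_0L}\Big(\max_{k\le m<l}\rho_m\Big)\,\e^{Y_i(k,l)}|y_k| .
$$
The same formula holds with $l$ replaced by any earlier time, so $\rho_m\le C$
by induction on $m$. The sum is therefore at most
$\e^{-c_0L/2}\e^{Y_i(k,l)}|y_k|$. Now \eqref{free} follows from (ii).

\medskip

{\bf Step 2. Times that are not free.} Let $k\ge L$ be such a time. Decompose
$\bar x_{k-L}$ along $W$ and its orthogonal complement. By (v),
$$
\e^{-c_0L}|x_k|<|\bar x_k|\le C\e^{L^{2/3}}\bar N(\bar x_{k-L})
+C\e^{-4c_0L+L^{2/3}}|x_k| .
$$
Hence $\bar N(\bar x_{k-L})\ge\e^{-2c_0L}|x_k|$. By (iii) and (v),
$\bar N(\bar x_k)\ge\e^{-L}|x_k|$. Let $j=j(k)$ be a critical index that
maximizes $N_j(\bar x_k)$. By (iii) again,
\begin{equation}\label{bound}
\log|x_l|\ge\log|x_k|+Y_j(k,l)-2L\qquad(k\le l\le n+L^4).
\end{equation}

\medskip

{\bf Step 3. Summation.} Starting at time $L$, we cut the time axis into pieces
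by stopping times. Let $k$ be the current time.
\begin{itemize}
\item If $k$ is free, the next piece ends at the first time that is not free.
\item If $k$ is not free and $j(k)\sim i$, the next piece is the whole future.
\item If $k$ is not free and $j(k)\not\sim i$, the next piece is $[k,k+L^4]$.
We call it a \emph{block}.
\end{itemize}
The \emph{gain} on an interval $[k,l]$ is $\log|x_l|-\log|x_k|-Y_i(k,l)$. Since
$Y_i$ is subadditive, the gain on $[0,l]$ is at least the sum of the gains on
the pieces, the last of which is cut at $l$. Under (i)--(v), a piece of the
first kind has gain at least $-L$ by \eqref{free}. A piece of the second kind
has gain at least $-3L$ by \eqref{bound} and (iv).

For a block, let $\mathcal G$ be the event
$\log|x_{k+L^4}|\ge\log|x_k|+Y_j(k,k+L^4)+L^2$, where $j=j(k)$. By
\eqref{gain}, $\P(\mathcal G\mid\cF_k)\ge c$. Under (i)--(v), inequality
\eqref{bound} shows that the gain on the block is at least
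$$
U=Y_j(k,k+L^4)-Y_i(k,k+L^4)-2L+L^2\,1_{\mathcal G}.
$$
The variable $U$ is defined whether or not (i)--(v) hold. As $i$ and $j$ are
critical, Lemma \ref{l-irr} (b) gives
$$
\E[U-L\mid\cF_k]\ge cL^2,\qquad \E\big[|U|^r\mid\cF_k\big]\le C_rL^{2r}.
$$
By Burkholder's inequality, the sum of $U-L$ over the first $m$ blocks is below
$-L^3$ with probability at most $C_rm^{r/2}(L+cm)^{-r}$. Summing over $m$, we
see that w.o.p.\ all these partial sums are at least $-L^3$.

Every piece of the first kind, except possibly one, is preceded by a block. The
term $-L$ pays for its loss. By (i), the interval $[0,L]$ and a block cut at
$l$ together lose at most $4L^{9/2}$. So w.o.p.\ the gain on $[0,l]$ is at
least $-L^5\ge-n^\eps$ for all $l\le n$. This is \eqref{goal}.
\end{proof}

\end{document}
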